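# Weak domination implies strong domination: Oleszkiewicz's problem and the dual Sudakov conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y=\sum\xi_iy_i$, where the $y_i$ are arbitrary vectors and the $\xi_i$ are independent symmetric variables with log-concave tails, for example random signs. We prove that every centered random vector whose one-dimensional marginals are dominated by those of $Y$ is dominated in convex order by a universal multiple of $Y$. This solves Oleszkiewicz's problem on Bernoulli series. The main tool is a shift inequality for all symmetric log-concave measures, which also proves the generalized dual Sudakov conjecture of Mendelson, Milman and Paouris. Finally, we disprove the nonlinear comparison conjectured by Bednorz and Martynek.

## 1. Results

The letters $C,c$ denote positive universal constants, and $\varepsilon_i$ are independent random signs. For a random vector $X$ in $\mathbb R^d$ put
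$$\Lambda_X(t)=\log\mathbb E e^{\langle t,X\rangle},\qquad \Lambda_X^*(x)=\sup_t\,(\langle t,x\rangle-\Lambda_X(t)).$$
Write $X\preceq Y$ if $\mathbb Ef(X)\le\mathbb Ef(Y)$ for every convex $f:\mathbb R^d\to\mathbb R$. A symmetric variable $\xi$ has *log-concave tails* if $r\mapsto\mathbb P(|\xi|\ge r)$ is log-concave on $[0,\infty)$.

### Oleszkiewicz's problem

Let $X=\sum\varepsilon_ix_i$ and $Y=\sum\varepsilon_iy_i$ be series in a Banach space $F$. Oleszkiewicz asked whether domination of the tails of $\phi(X)$ by those of $\phi(Y)$, for all $\phi\in F^*$, implies domination of $\|X\|$ by $\|Y\|$; see [La1] and [BM, §5]. The following was known.

- For Gaussian $Y$ the analogous statement follows from Talagrand's majorizing measure theorem [Ta]. Van Handel [vH] obtained its convex order form.
- Latała [La1] proved the implication when $Y$ satisfies a convex hull regularity condition, and related the question to the Bernoulli conjecture.
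- Using the Bernoulli theorem of Bednorz and Latała [BL], Bednorz and Martynek [BM] compared the expected norms when $\phi\mapsto(\phi(y_i))_i$ maps $F^*$ **onto** $\ell^2$, and also under a different domination hypothesis. They left the general case open.
- Hu, Wang and Wu [HWW] recently proved decomposition and convex hull theorems for log-concave tails. For finite sums, these compare the expected norms when the $y_i$ are linearly independent.

The obstacle is that domination is assumed only on the subspace $\{(\phi(y_i))_i:\phi\in F^*\}$, while the decomposition theorems produce vectors outside it. We make no assumption on the $y_i$, and $X$ need not be a series.

**Theorem A.** Let $Y=\sum_{i=1}^n\xi_iy_i$, where $y_i\in\mathbb R^d$ and the $\xi_i$ are independent and symmetric with log-concave tails. If $X$ is any random vector with $\Lambda_X\le\Lambda_Y$, then $X\preceq CY$.

**Corollary B.** Let $Y=\sum_{i\ge1}\xi_iy_i$ converge almost surely in a separable Banach space $F$, with $\xi_i$ as above. Let $X$ be any random vector in $F$ such that $\|\phi(X)\|_p\le\|\phi(Y)\|_p$ for all $\phi\in F^*$ and all even integers $p\ge2$. Then for all $p\ge1$ and $u>0$,
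$$(\mathbb E\|X\|^p)^{1/p}\le C(\mathbb E\|Y\|^p)^{1/p},\qquad \mathbb P(\|X\|\ge Cu)\le C\,\mathbb P(\|Y\|\ge u).$$

Weak tail domination, meaning $\mathbb P(|\phi(X)|>u)\le A\,\mathbb P(|\phi(Y)|>u/A)$ for some $A\ge1$ and all $\phi,u$, implies the hypothesis for $X/A^2$. So Oleszkiewicz's question has a positive answer. The proof uses neither the Bernoulli theorem nor the majorizing measure theorem.

### The dual Sudakov conjecture

Let $Y$ be a symmetric log-concave vector in $\mathbb R^d$ with law $\mu$. Put $|t|_{Y,p}=\|\langle t,Y\rangle\|_p$. The centroid body $Z_p$ is the convex set with support function $|\cdot|_{Y,p}$.

Mendelson, Milman and Paouris [MMP] conjectured that, for every norm, $Z_p$ can be covered by $e^{Cp}$ balls of radius $C\,\mathbb E\|Y\|$. They proved this for ellipsoids, for $p\ge d$, and, up to logarithmic factors in $d$, for cubes. We prove it in full.

**Theorem C.** Let $L$ be a closed symmetric convex set with $\mu(L)>0$. Then
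$$\mu(x/2+2L)\ \ge\ e^{-\Lambda_Y^*(x)}\mu(L)\qquad\text{for all }x\in\mathbb R^d.\tag{1}$$
For $p\ge1$ and $0<\theta\le1$, the body $Z_p$ is covered by at most $e^{\theta p}/\mu(L)$ translates of $(16/\theta)L$ centered in $Z_p$. In particular, for every seminorm, it is covered by at most $2e^{\theta p}$ balls of radius $32\,\mathbb E\|Y\|/\theta$.

**Corollary D.** Let $Y$ be any symmetric log-concave vector in $\mathbb R^d$.

1. If $\Lambda_X\le\Lambda_Y$, then $\mathbb E\|X\|\le C\log(2d)\,\mathbb E\|Y\|$ for every norm.
2. If $p\ge1$, $T\subset\mathbb R^d$ is finite, $|T|\ge e^{Cp^2}$, and $|t-s|_{Y,p}\ge a$ for distinct $s,t\in T$, then $\mathbb E\max_{t\in T}\langle t,Y\rangle\ge ca$.

Part 2 was known for unconditional vectors [La2]. For that class, [BMM] proposes a proof with the conjectured threshold $e^p$. For general log-concave vectors I do not reach that threshold, nor remove the logarithm in part 1.

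### The nonlinear conjecture

Put $B_t=\sum t_i\varepsilon_i$ and $b(T)=\mathbb E\sup_{t\in T}B_t$. Conjecture 2 of [BM] asserts that domination of the moments of increments implies comparison of $b$, with no linearity assumption. This is false.

**Theorem E.** For every integer $N\ge2$ there are a finite set $T\subset\ell^2$ and a map $\varphi:T\to\ell^2$ such that
$$\|B_{\varphi(t)}-B_{\varphi(s)}\|_p\le\|B_t-B_s\|_p\qquad(s,t\in T,\ p\ge1),$$
while $b(T)\le3$ and $b(\varphi(T))\ge cN$.

### Tools

We use the following classical facts; for the first and third see [BGVV].

- Log-concavity is preserved by products and linear images. The measures of parallel sections of a convex set, taken with respect to a log-concave measure, form a log-concave function.
- Anderson's inequality [An]: $\nu(x+L)\le\nu(L)$ if $\nu$ is symmetric log-concave and $L$ is symmetric convex.
- Borell's inequality: $(\mathbb E\|Y\|^p)^{1/p}\le C(p/q)(\mathbb E\|Y\|^q)^{1/q}$ for log-concave $Y$, any seminorm, and $p\ge q\ge1$.
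- Kantorovich duality [Vi, Theorem 5.10], in the form stated in Lemma 5.

Fixing the law of a random index and optimizing over couplings goes back to Fernique. Its combination with tensorization and information constraints is influenced by [Li, vH, LZ, Zh].

After restricting to the span of its support, we may assume that a symmetric log-concave vector has a density. A vector $X$ with $\Lambda_X\le\Lambda_Y$ lies in that span almost surely.

## 2. Proof of Theorem C

Let $f$ be the density of $Y$, let $Y'$ be an independent copy, and write $\Lambda=\Lambda_Y$. Given $Y+Y'=s$, the density of $Y'$ is proportional to $f(u)f(s-u)$. It is log-concave and symmetric about $s/2$. Anderson's inequality gives
$$\mathbb P(Y'\in L\mid Y+Y')\le\mathbb P(Y'-Y\in2L\mid Y+Y').$$
Multiply by $e^{\langle t,Y+Y'\rangle}$ and take expectations. By symmetry, $\int_Le^{\langle t,y\rangle}d\mu\ge\mu(L)$. Therefore
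$$
\begin{aligned}
e^{\Lambda(t)}\mu(L)&\le\mathbb E\,e^{\langle t,Y+Y'\rangle}1_{\{Y'-Y\in2L\}}\\
&\le\mathbb E\,e^{2\langle t,Y\rangle}1_{\{Y'-Y\in2L\}}
\le\sup_y e^{2\langle t,y\rangle}\mu(y+2L).
\end{aligned}
$$
The middle step uses $ab\le(a^2+b^2)/2$ and the exchangeability of $Y,Y'$.

The function $\Phi(y)=-\log\mu(y+2L)$ is proper, convex and lower semicontinuous. We have shown that $\Phi^*(2t)\ge\Lambda(t)+\log\mu(L)$. By Legendre duality,
$$\Phi(x/2)=\sup_t\,(\langle t,x\rangle-\Phi^*(2t))\le\Lambda^*(x)-\log\mu(L).$$
This is (1).

We now argue as in Talagrand's proof of the Gaussian dual Sudakov inequality. Let $D\subset\{\Lambda^*\le p\}$, where $p\ge0$. For $x\in D$, convexity gives $\Lambda^*(\theta x)\le\theta p$, so $\mu(\theta x/2+2L)\ge e^{-\theta p}\mu(L)$. Taking a maximal disjoint family of these sets shows that
$$D\text{ is covered by at most }e^{\theta p}/\mu(L)\text{ sets }x+(8/\theta)L,\quad x\in D.\tag{2}$$

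It remains to check that $Z_p/2\subset\{\Lambda^*\le p\}$ for $p\ge1$. The inequality $|u|^p\le2(p/e)^p\cosh u$ shows that $\Lambda(t)\le p$ implies $|t|_{Y,p}\le2p$. If $p<\Lambda(t)<\infty$, apply this to $pt/\Lambda(t)$. Thus $|t|_{Y,p}\le2\max(p,\Lambda(t))$ for all $t$, which gives the inclusion.

For the last assertion take $L=\{y:\|y\|\le2\mathbb E\|Y\|\}$. ∎

## 3. Large convex sets contain large symmetric sets

We will need (2) for convex sets that are not symmetric. The next proposition supplies the passage, and it is the essential use of independence.

**Proposition 1.** Let $\mu$ be a linear image of a finite product of even log-concave densities on $\mathbb R$. Let $K$ be closed and convex with $\mu(K)=\beta>0$. There are a point $z$ and a closed symmetric convex set $L$ such that
$$z+L/\kappa\subset K,\qquad\mu(L)\ge\beta^8/32,\qquad\text{where }\kappa=804.$$

Reflecting $K$ in a random midpoint is a classical device (compare [MP]). Its usual form loses a factor exponential in the dimension. We avoid that loss by using two midpoints, each for its own set of coordinates.

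**Lemma 2.** Let $\eta,\eta'$ be independent with the same even log-concave density on $\mathbb R$. Put $S=(\eta+\eta')/2$, and let $\mu_s$ be the law of $(\eta-\eta')/2$ given $S=s$. There is a function $w\ge1$ such that
$$\mu_s([-r,r])\le w(s)\,\mathbb P(|\eta|\le402r)\qquad(r\ge0),\tag{3}$$
$$\mathbb E\big[\sqrt{w(S)}\,1_{\{w(S)>1\}}\big]\le\mathbb P(w(S)=1).\tag{4}$$

*Proof.* Scale so that the density satisfies $f(0)=1$, and put $Q(r)=\mathbb P(|\eta|>r)$. Integrating $f(r+u)\le f(r)f(u)$ over $u\ge0$ gives $Q(r)\le f(r)$. Since $Q$ is log-concave with $Q(0)=1$ and $Q'(0+)=-2$, we also have $Q(r)\le e^{-2r}$ and $Q(2r)\le Q(r)^2$.

Let $a(s)=\int f(s+u)f(s-u)\,du\le1$. The density of $S$ is $2a$, and we consider only $s$ with $a(s)>0$. The density of $\mu_s$ is $f(s+u)f(s-u)/a(s)$. It is bounded by $M(s)=f(s)^2/a(s)$, and $\mathbb EM(S)\le2\int f^2\le2$.

Call $s$ *good* if $|s|\le2$ and $M(s)\le20$. Put $w(s)=1$ for good $s$, and $w(s)=2+M(s)$ otherwise. The probability that $S$ is not good is at most $2e^{-4}+1/10<1/6$. By Cauchy–Schwarz, the left side of (4) is at most $2/\sqrt6<5/6$. This proves (4).

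For (3) there are three cases.

- If $s$ is not good, then $\mu_s([-r,r])\le\min(1,2rM(s))\le(2+M(s))(1-e^{-804r})$.
- If $s$ is good and $r\le1/80$, then $\mu_s([-r,r])\le40r\le1-e^{-80r}\le1-Q(402r)$.
- If $s$ is good and $r\ge1/80$, then
$$\mu_s(|u|>r)\ge2\int_r^{r+1/2}f(s+u)f(s-u)\,du\ge f(r+\tfrac52)^2\ge Q(2r+5)\ge Q(402r).\qquad∎$$

**Lemma 3.** Let $S_1,\dots,S_n$ be independent, and let $w_i\ge1$ satisfy (4) for $S_i$. If $\mathbb P(S\in\mathcal S)>0$, then
$$\inf_{s,s'\in\mathcal S}\ \prod_i\min(w_i(s_i),w_i(s_i'))\le\mathbb P(S\in\mathcal S)^{-2}.$$

*Proof.* It suffices to prove the following statement and apply it to multiples of $1_{\mathcal S}$: if $F,G\ge0$ are bounded and
$$F(s)G(s')\le\prod_i\min(w_i(s_i),w_i(s'_i))\quad\text{for all }s,s',$$
then $\mathbb EF(S)\,\mathbb EG(S)\le1$. As with Maurey's property $(\tau)$, integrating one coordinate at a time reduces this to $n=1$.

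Let $\Gamma=\{w=1\}$ and $\rho=\sup_\Gamma F\cdot\sup_\Gamma G\le1$. For all $s,s'$ we have $F(s)\sup_\Gamma G\le1$ and $G(s')\sup_\Gamma F\le1$. Hence $\rho F(s)G(s')\le1$. It follows that $F(s)G(s')-1$ is at most

- $-(1-\rho)$, if both points lie in $\Gamma$;
- $0$, if exactly one does;
- $(1-\rho)F(s)G(s')\le(1-\rho)\sqrt{w(s)w(s')}$, if neither does.

Integrate over independent $s,s'$ and use (4). ∎

*Proof of Proposition 1.* The statement passes to linear images: pull $K$ back, and take the closure of the image of the resulting $L$. So let $\mu$ be a product, with independent samples $Y,Y'$.

Put $S=(Y+Y')/2$. The law $\mu_s$ of $(Y-Y')/2$ given $S=s$ is a product of the measures in Lemma 2. Let $K_s=(K-s)\cap(s-K)$. Then $\mathbb E\mu_S(K_S)=\beta^2$, so the set
$$\mathcal S=\{s:\mu_s(K_s)\ge\beta^2/2\}$$
has probability at least $\beta^2/2$. By Lemma 3 there are $s,s'\in\mathcal S$ and a set of coordinates $I$ with
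$$\prod_{i\in I}w_i(s_i)\prod_{i\notin I}w_i(s'_i)\le8\beta^{-4}.$$

We replace the factors of $\mu_s$ one at a time, as in Kanter's comparison argument [Ka]. Integrate $1_{K_s}$ against symmetric log-concave measures in all coordinates but one. The result is an even log-concave function of the remaining coordinate, hence a mixture of indicators of symmetric intervals.

By (3), for $i\in I$ we may therefore replace the $i$th factor by the law of $Y_i/402$, at the cost of a factor $w_i(s_i)$. For $i\notin I$ we may replace it by $\delta_0$ at no cost. Writing $Y_I$ for the coordinate projection, we get
$$\beta^2/2\le\mathbb P(Y_I\in402K_s)\prod_{i\in I}w_i(s_i).$$
The same holds with $s'$ and $I^c$. Set
$$L=402\big[(K_s\cap\mathbb R^I)+(K_{s'}\cap\mathbb R^{I^c})\big].$$
By independence, $\mu(L)\ge(\beta^2/2)^2\beta^4/8=\beta^8/32$. By convexity, $(s+s')/2+L/804\subset K$. ∎

## 4. Proof of Theorem A

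Let $Y$ have a symmetric log-concave law $\mu$, and write $\Lambda=\Lambda_Y$. Call $X$ *dominated* if $\Lambda_X\le\Lambda$. Conditional expectations of dominated vectors are dominated, by Jensen's inequality.

Write $H$ for Shannon entropy, with natural logarithms. If $X$ is discrete and dominated, then $\mathbb P(X=x)e^{\langle t,x\rangle}\le e^{\Lambda(t)}$ for all $t,x$. Hence
$$\Lambda^*(x)\le-\log\mathbb P(X=x),\qquad\mathbb E\Lambda^*(X)\le H(X).\tag{5}$$
Consequently, for any bounded random vector $\tau$ and any $\lambda>0$,
$$\mathbb E\langle X,\tau\rangle\le\frac{H(X)+\mathbb E\Lambda(\lambda\tau)}{\lambda}.\tag{6}$$

The plan is to halve the entropy of $X$ repeatedly. Each halving loses some correlation with $\tau$. We bound these losses by the gains at successive stages of a coupling of $Y$ with $\tau$, so that they can be summed.

### Two lemmas

**Lemma 4.** Let $X$ be discrete and dominated, with $H(X)<\infty$. Let $\mathcal A$ be a finite partition of the probability space. For $A\in\mathcal A$ let $L_A$ be a closed symmetric convex set of positive $\mu$-measure. There is a partition $\mathcal U$ that refines $\mathcal A$ and is determined by $\mathcal A$ and $X$, such that $X'=\mathbb E[X\mid\mathcal U]$ satisfies $X-X'\in128L_A$ on each $A$, and
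$$H(X')\le H(\mathcal A)+\tfrac14H(X)+4+\sum_A\mathbb P(A)\log\frac1{\mu(L_A)}.$$

*Proof.* Put $J=\lceil\Lambda^*(X)\rceil$. By (5), $\mathbb EJ\le H(X)+1$. Comparison with a geometric distribution gives
$$H(J)\le\mathbb EJ/8-\log(1-e^{-1/8})\le\mathbb EJ/8+3.$$

For each $A$ and $j$, use (2) to cover $\{\Lambda^*\le j\}$ by at most $e^{j/8}/\mu(L_A)$ translates of $64L_A$. Let $\mathcal U$ record $A$, $J$, and the first translate in the corresponding cover that contains $X$. By convexity, $X'$ lies in the same translate as $X$. The entropy bound follows from $H(X')\le H(\mathcal U)$ and the chain rule. ∎

From here through Proposition 6, $\mu$ is as in Proposition 1.

**Lemma 5.** Let $\nu\le e^q\mu$ be a probability measure. Let $\Delta$ be a centered random vector with finitely many values. Let $g$ be the maximum of $\mathbb E\langle V,\Delta\rangle$ over couplings with $V\sim\nu$. There is a closed symmetric convex set $L$ with $\mu(L)\ge e^{-8q-10}$ such that
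$$\mathbb E\langle\zeta,\Delta\rangle\le2\kappa g$$
for every bounded $L$-valued random vector $\zeta$, however it is coupled with $\Delta$.

*Proof.* Let $\Delta$ take the values $v_j$ with probabilities $\pi_j$. Kantorovich duality says that the maximum is attained, and that there are numbers $c_j$ with $\sum\pi_jc_j=0$ such that
$$\psi(y)=\max_j(\langle y,v_j\rangle-c_j)\quad\text{satisfies}\quad\int\psi\,d\nu=g.$$
Since $\mathbb E\Delta=0$, averaging over $j$ shows that $\psi\ge0$. By Markov's inequality, $K=\{\psi\le2g\}$ has $\nu(K)\ge1/2$. Thus $\mu(K)\ge e^{-q}/2$.

Take $z,L$ from Proposition 1. Then $\mu(L)\ge2^{-13}e^{-8q}\ge e^{-8q-10}$, and
$$\mathbb E\langle\zeta/\kappa,\Delta\rangle=\mathbb E\langle z+\zeta/\kappa,\Delta\rangle\le\mathbb E\psi(z+\zeta/\kappa)+\sum\pi_jc_j\le2g.\qquad∎$$

### The main estimate

For a random vector $\tau$ with finitely many values, let $W(\tau)$ be the maximum of $\mathbb E\langle Y,\tau\rangle$ over all couplings of its law with $\mu$.

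**Proposition 6.** If $X,\tau$ are defined on a finite probability space $\Omega$ and $X$ is dominated, then
$$\mathbb E\langle X,\tau\rangle\le C_0W(\tau),\qquad C_0=7\cdot256\,\kappa.$$

*Proof.* Discard points of probability zero. Define
$$G(h)=\max\{\mathbb E\langle Z,\tau\rangle:\ Z:\Omega\to\mathbb R^d\text{ dominated},\ H(Z)\le h\}.$$
The maximum exists because $\Omega$ has finitely many partitions and the dominated vectors form a compact set, by (5). The function $G$ is nondecreasing, and $G(h)\ge\mathbb E\langle X,\tau\rangle$ for $h\ge\log|\Omega|$.

*Step 1: a filtration.* Fix $h_1\ge128$ and an integer $N$. For $1\le n\le N$ put $h_n=128^{n-1}h_1$, and choose $X_n$ attaining $G(h_n)$. Let $\mathcal A_n$ be the partition generated by $X_1,\dots,X_n$, with $\mathcal A_0$ trivial. Then
$$H(\mathcal A_{n-1})\le h_1+\dots+h_{n-1}\le h_n/127.$$
Put $\Delta_n=\mathbb E[\tau\mid\mathcal A_n]-\mathbb E[\tau\mid\mathcal A_{n-1}]$.

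*Step 2: a coupling.* We attach a probability measure $\nu_A$ to each cell at each level, starting with $\nu_\Omega=\mu$.

Given $A\in\mathcal A_{n-1}$, couple $V\sim\nu_A$ with a random cell $B\in\mathcal A_n$ of law $\mathbb P(\,\cdot\mid A)$ so as to maximize $\mathbb E\langle V,\Delta_n(B)\rangle$. Call the maximum $g_A$, and let $\nu_B$ be the conditional law of $V$ given $B$. Then
$$\sum_{B\subset A}\mathbb P(B)\nu_B=\mathbb P(A)\nu_A.$$
In particular, $\nu_A\le\mu/\mathbb P(A)$ for every cell $A$.

Now sample $\omega\in\Omega$, and then sample $Y$ from the measure attached to the cell of $\mathcal A_N$ containing $\omega$. The conditional law of $Y$ given any cell $A$ is $\nu_A$. In particular $Y\sim\mu$. Put $g_n=\sum_{A\in\mathcal A_{n-1}}\mathbb P(A)g_A$. Since $\mathbb EY=0$, and $Y,\tau$ are conditionally independent given $\mathcal A_N$,
$$\sum_{n=1}^Ng_n=\sum_{n=1}^N\mathbb E\langle Y,\Delta_n\rangle=\mathbb E\langle Y,\tau\rangle\le W(\tau).\tag{7}$$

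*Step 3: halving the entropy.* For $A\in\mathcal A_{n-1}$, apply Lemma 5 to $\nu_A$ and the conditional law of $\Delta_n$ on $A$, with $q=-\log\mathbb P(A)$. This gives sets $L_A$. Apply Lemma 4 to $X_n$, $\mathcal A_{n-1}$ and these sets. The resulting vector $X_n'$ is dominated, and
$$H(X_n')\le9H(\mathcal A_{n-1})+\frac{h_n}4+14\le\frac{9h_n}{127}+\frac{h_n}4+14\le\frac{h_n}2.$$
The difference $X_n-X_n'$ is $\mathcal A_n$-measurable, has conditional mean zero given $\mathcal A_{n-1}$, and lies in $128L_A$ on $A$. Lemma 5 therefore gives
$$G(h_n)-G(h_n/2)\le\mathbb E\langle X_n-X_n',\tau\rangle=\mathbb E\langle X_n-X_n',\Delta_n\rangle\le256\kappa\,g_n.$$

*Step 4: summation.* By (7),
$$\sum_{n=1}^N\big(G(h_n)-G(h_n/2)\big)\le256\kappa\,W(\tau).$$
Add these inequalities for the seven choices $h_1=2^7,2^8,\dots,2^{13}$. The left sides telescope to $G(2^{7N+6})-G(64)$. Take $N$ large and bound $G(64)$ by (6). For every $\lambda>0$ we obtain
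$$\mathbb E\langle X,\tau\rangle\le C_0W(\tau)+\frac{64+\mathbb E\Lambda(\lambda\tau)}\lambda.\tag{8}$$

*Step 5: tensorization.* The measure $\mu^{\otimes k}$ also satisfies the hypothesis of Proposition 1. Apply (8) to it and to $k$ independent copies of $(X,\tau)$. Domination is preserved, and the new value of $W$ is at most $kW(\tau)$. Dividing by $k$ and letting $k\to\infty$ removes the number $64$ from (8). Finally let $\lambda\to0$, using $\Lambda(t)=O(|t|^2)$ near zero. ∎

### Conclusion of the proof

First let $\mu$ be as in Proposition 1. Let $f$ be convex, and let $X$ be dominated with finitely many values. Choose $\tau\in\partial f(X/C_0)$ as a function of $X$. Proposition 6 and Young's inequality give
$$\mathbb Ef(X/C_0)=\mathbb E\langle X/C_0,\tau\rangle-\mathbb Ef^*(\tau)\le W(\tau)-\mathbb Ef^*(\tau)\le\mathbb Ef(Y).$$
For general dominated $X$, apply this to its conditional expectations on increasing finite partitions that generate $\sigma(X)$. Subtract an affine minorant of $f$ and use Fatou's lemma. Thus $X\preceq C_0Y$.

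Now let $\xi\not\equiv0$ be symmetric with log-concave tails. Put $Q(r)=\mathbb P(|\xi|\ge r)$ and $m=\mathbb E|\xi|$. Let $\eta$ have the log-concave density $Q(|u|)/(2m)$. We claim that
$$\eta\preceq\xi\preceq3\eta.\tag{9}$$
For symmetric variables it suffices to test the functions $(|u|-r)_+$, $r\ge0$. Since $Q(r+u)\le Q(r)Q(u)$,
$$\mathbb P(|\eta|>r)=\mathbb E(|\xi|-r)_+/m\le Q(r).$$
This proves the first relation in (9). For $r\ge m/2$,
$$\mathbb E(3|\eta|-r)_+\ge2r\,\mathbb P(|\eta|>r)\ge\mathbb E(|\xi|-r)_+.$$
For $r\le m/2$, use $\mathbb E|\eta|=\mathbb E\xi^2/(2m)\ge m/2$ to get $\mathbb E(3|\eta|-r)_+\ge m\ge\mathbb E(|\xi|-r)_+$. This proves (9).

Convex order is preserved by independent sums. So $\tilde Y=\sum\eta_iy_i$ satisfies $\tilde Y\preceq Y\preceq3\tilde Y$. If $\Lambda_X\le\Lambda_Y$, then $\Lambda_X\le\Lambda_{3\tilde Y}$, and hence $X\preceq3C_0\tilde Y\preceq3C_0Y$. ∎

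## 5. Proof of Corollary B

Multiplying $X$ by an independent sign, we may assume that it is symmetric. Expanding $\cosh$ then gives $\mathbb Ee^{\phi(X)}\le\mathbb Ee^{\phi(Y)}$ for all $\phi$.

Fix $\phi_1,\dots,\phi_d$ in the dual unit ball. Let $\bar X$ and $\bar Y=\sum\xi_iv_i$ be the images of $X,Y$ in $\mathbb R^d$. We first control the tail of this series.

Put $m_i=\mathbb E|\xi_i|$. The relation $\mathbb E|\eta_i|^k\le\mathbb E|\xi_i|^k$ from (9) reads $\mathbb E|\xi_i|^{k+1}\le(k+1)m_i\mathbb E|\xi_i|^k$. Hence $\mathbb E|\xi_i|^k\le k!\,m_i^k$. The three-series theorem and the Paley–Zygmund inequality now show that $\delta_N^2=\sum_{i>N}m_i^2|v_i|^2\to0$.

Let $\Xi$ be independent of the $\xi_i$, with $d$ independent coordinates of density $e^{-|u|}/2$. The moment bound gives
$$\mathbb E\exp\Big\langle t,\sum_{i>N}\xi_iv_i\Big\rangle\le\frac1{(1-\delta_N^2|t|^2)_+}\le\mathbb E\exp\langle t,\sqrt d\,\delta_N\Xi\rangle.$$
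By Theorem A,
$$\bar X\preceq C\Big(\sum_{i\le N}\xi_iv_i+\sqrt d\,\delta_N\Xi\Big).$$
Apply this to $|\cdot|_\infty^p$. By symmetry, the moments of the partial sums are at most those of $\bar Y$. Let $N\to\infty$, and then let the $\phi_j$ exhaust a norming sequence. This proves the moment inequality.

For tails, put $a_p=(\mathbb E\|Y\|^p)^{1/p}$. By (9) and Borell's inequality, the partial sums satisfy $a_p\le C(p/q)a_q$ for $p\ge q\ge1$. Almost sure convergence and Paley–Zygmund show that they are bounded in every $L_p$, so the same holds for $Y$. Paley–Zygmund then gives a universal $\gamma\ge1$ with
$$\mathbb P(\|Y\|\ge a_p/2)\ge e^{-\gamma p}\qquad(p\ge1).$$
If $\mathbb P(\|Y\|\ge u)<e^{-\gamma p}$, then $a_p<2u$. The moment inequality at exponent $\gamma p$ and Markov's inequality give $\mathbb P(\|X\|\ge Cu)\le e^{-\gamma p}$. Optimizing over $p$ proves the claim when $\mathbb P(\|Y\|\ge u)<e^{-\gamma}$. Otherwise it is trivial. ∎

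## 6. Proof of Corollary D

**Part 1.** We may assume that $Y$ has identity covariance. Then $X$ is centered with covariance at most the identity. Put $m=\mathbb E\|Y\|$. By Borell's inequality, every $t$ in the dual unit ball satisfies $|t|\le Cm$ and $\Lambda_Y(ct/m)\le1$.

Replace $X$ by its conditional expectation on the grid of cubes of side $d^{-1/2}$. This changes $\mathbb E\|X\|$ by at most $Cm$ and gives $H(X)\le Cd\log(2d)$.

Apply Lemma 4 with the trivial partition and $L=\{\|y\|\le2m\}$. As long as $H(X)\ge128$, it halves the entropy and changes $\mathbb E\|X\|$ by at most $256m$. After at most $C\log(2d)$ steps the entropy is below $128$. Then (6), with $\tau$ a norming functional for $X$ and $\lambda=c/m$, bounds the remaining expected norm by $Cm$.

**Part 2.** Put $\|x\|=\max_{s,t\in T}\langle x,t-s\rangle$ and $m=\mathbb E\|Y\|=2\mathbb E\max_T\langle t,Y\rangle$. We may assume $m>0$. Distances in $T$ refer to $|\cdot|_{Y,p}$.

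For $\rho\ge32m$, Theorem C gives a $\rho$-net of $(Z_p,\|\cdot\|)$ with at most $e^\ell$ points, where $\ell=1+32mp/\rho$. We claim that every $16\rho$-separated set $T'\subset T$ of diameter at most $64\rho$ has $\log|T'|\le C\ell^2$.

Translate so that $0\in T'$. For distinct $t,s\in T'$ there are a net point $x$ and a number $r\in\rho\mathbb Z$, $|r|\le64\rho$, with
$$\langle x,t\rangle\ge r+7\rho,\qquad\langle x,s\rangle\le r-7\rho.$$
We use the pairing argument familiar from fat-shattering estimates. Pair off the points of $T'$ and keep the pairs with the most common $(x,r)$. This yields two subsets on opposite sides, each of size at least $|T'|/(400e^\ell)$. If $|T'|\ge(400e^\ell)^D$, repeating the step builds a binary tree of depth $D$.

Follow a random branch $\varepsilon_1,\dots,\varepsilon_D$ to a point $\tau$ of its leaf. The functional $x_k$ used at step $k$ depends only on $\varepsilon_{<k}$. The vector $V=D^{-1}\sum\varepsilon_kx_k$ lies in $Z_p$, and $\mathbb E\langle V,\tau\rangle\ge7\rho$.

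Let $U$ be a net point nearest to $V$, and let $\tau'$ be a conditionally independent copy of $\tau$ given $U$. Then $\mathbb E\langle V,\tau-\tau'\rangle=\mathbb E\langle V-U,\tau-\tau'\rangle\le\rho$. Pinsker's inequality and the chain rule for mutual information give
$$6\rho\le\mathbb E\langle V,\tau'\rangle\le\frac{64\rho}D\sum_k\sqrt{2I(\varepsilon_k;U\mid\varepsilon_{<k})}\le64\rho\sqrt{2\ell/D}.$$
So $D\le C\ell$, which proves the claim.

Every subset of $T$ of diameter at most $64\rho$ therefore splits into at most $e^{C\ell^2}$ sets of diameter at most $32\rho$. By Borell's inequality, $T$ has diameter at most $Cpm$. Iterate with $\rho=2^j\cdot32m$, for $j$ decreasing from $\lceil C+\log_2p\rceil$ to $0$. Since $\sum_j(1+2^{-j}p)^2\le Cp^2$, this splits $T$ into at most $e^{Cp^2}$ sets of diameter at most $1024m$. If $|T|$ is larger than that, two points share a set, and $a\le1024m$. ∎

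## 7. Proof of Theorem E

Put $k_n=N^{2n}$ and $M=N^4k_N$. The index set consists of all $\sigma=(\sigma^1,\dots,\sigma^N)$ with $\sigma^n\in\{-1,1\}^{k_n}$.

Choose coordinate vectors $e_\sigma$, and unit vectors $u_{n,v}$ for $n\le N$ and $v\in\{-1,1\}^{k_n}$, all with disjoint supports. Each $u_{n,v}$ has $M$ coordinates equal to $M^{-1/2}$. Define
$$t(\sigma)=e_\sigma+\sum_{n=1}^N\frac{u_{n,\sigma^n}}{N\sqrt{k_n}},\qquad\varphi_0(t(\sigma))=\Big(\frac{\sigma^1}{k_1},\dots,\frac{\sigma^N}{k_N}\Big),$$
and let $T=\{t(\sigma)\}$. Choosing $\sigma$ to match the signs shows that $b(\varphi_0(T))=N$. The subgaussian maximal inequality gives
$$b(T)\le1+\sum_{n=1}^N\frac{\sqrt{2k_n\log2}}{N\sqrt{k_n}}\le3.$$

Let $t=t(\sigma)$ and $s=t(\sigma')$, where $\sigma,\sigma'$ first differ in block $n$. Block $j$ contributes at most $2\min(1,\sqrt{p/k_j})$ to the $L_p$ norm of the increment of $\varphi_0$, by the trivial bound and Khintchine's inequality. Hence
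$$\|B_{\varphi_0(t)}-B_{\varphi_0(s)}\|_p\le2+\min\Big(2N,\,4\sqrt{p/k_{n+1}}\Big)\le2+\frac{4\sqrt{\min(p,M)}}{N\sqrt{k_n}}.$$

Deleting coordinates does not increase the $L_p$ norm of a Bernoulli sum. Also $\|M^{-1/2}\sum_{i\le M}\varepsilon_i\|_p\ge c\sqrt{\min(p,M)}$ for $p\ge1$ [Hi]. Therefore
$$\|B_t-B_s\|_p\ge\max\Big(1,\ \frac{c\sqrt{\min(p,M)}}{N\sqrt{k_n}}\Big).$$
The map $\varphi=\varphi_0/C$ has the required properties. ∎
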